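\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Partial regularity for supercritical NLS]{Partial regularity and scattering for radial supercritical defocusing nonlinear Schr\"odinger systems in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions $u\colon [0,\infty)\times\R^3\to\C^m$ of the defocusing nonlinear Schr\"odinger system
$$ i\partial_t u+\Delta u=(\nabla F)(u),$$
where $F$ is positive, phase-rotation-invariant and homogeneous of order $p+1$, and $p>5$ is an arbitrary energy-supercritical exponent. The scalar equation with nonlinearity $|u|^{p-1}u$ is included, and it is now known that its smooth radial solutions can blow up. We prove that, although the equation has no dissipation, it has a structure theory like that of Leray and Scheffer for the Navier--Stokes equations. For radial $H^2$ data of any size, every global weak solution obtained by regularising the nonlinearity is bounded near each time outside a compact set of Hausdorff dimension at most $1-\frac{2}{p-1}$, and it scatters in $H^1$. In particular, a classical radial solution either blows up in finite time or scatters. No bound on a critical norm is assumed.

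The main step is an $\eps$-regularity theorem. In its proof, the role of dissipation is played by the escape of high frequencies from the origin.
\end{abstract}

\maketitle

\section{Introduction}

We give $\C^m$ the real inner product $\langle z,w\rangle\coloneqq\operatorname{Re}\sum_j z_j\overline{w_j}$, and take gradients with respect to it. By a \emph{defocusing potential of order $p+1$} we mean a function $F\colon\C^m\to\R$ that is smooth and positive away from the origin and satisfies $F(\lambda z)=|\lambda|^{p+1}F(z)$ for all $\lambda\in\C$. This paper concerns the initial value problem
\begin{equation}\label{nls}
i\partial_t u+\Delta u=(\nabla F)(u),\qquad u(0)=u_0,
\end{equation}
for a field $u\colon[0,\infty)\times\R^3\to\C^m$. The choice $m=1$, $F(z)=\frac{1}{p+1}|z|^{p+1}$ gives the scalar defocusing nonlinear Schr\"odinger equation (NLS). Regular solutions conserve the mass $\int|u|^2\,dx$ and the Hamiltonian
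$$H(u)\coloneqq\int_{\R^3}\tfrac12|\nabla u|^2+F(u)\,dx.$$
The scaling symmetry of \eqref{nls} preserves the norm of $\dot H^{s_c}$, where
$$ s_c\coloneqq\frac32-a,\qquad a\coloneqq\frac{2}{p-1}.$$

The scalar equation is well understood when $s_c\le1$, that is, when $p\le5$. Finite energy solutions are global, and they scatter if $\frac73<p\le 5$. See \cite{cazenave}, \cite{tao-book} for the subcritical theory, and \cite{bourgain-99}, \cite{ckstt} for the critical exponent $p=5$.

Our subject is the \emph{energy-supercritical} range $p>5$. Data $u_0\in H^2$ generate a unique maximal solution in $C([0,T_+);H^2)$, which we call the \emph{classical} solution, and $\|u(t)\|_{L^\infty}$ is unbounded if $T_+<\infty$. Bourgain \cite{bourgain-00} conjectured that smooth solutions of supercritical defocusing equations are global and scatter. Tao \cite{tao-nls} showed that the conservation laws cannot prove this, by constructing for every supercritical exponent a forced defocusing system with a singular solution. Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} then obtained blowup for the scalar equation in some dimensions $d\geq5$. Recently Buck, Carballeira, G\'omez-Serrano and Shi \cite{bcgs} obtained it in three dimensions, for $p=27$ and radial data in $C^\infty_c(\R^3)$. Stable blowup on a twelve-dimensional torus is the subject of \cite{openai}.

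These results leave two basic questions open. Is finite time blowup the only way in which Bourgain's conjecture can fail, or can a solution remain smooth forever without scattering? And what happens after a singularity? Global weak solutions have long been known to exist \cite{gv}, but the energy bounds alone allow such a solution to be singular at all later times. The large data scattering theorems in this range, such as \cite{kv} and \cite{murphy}, assume that the $\dot H^{s_c}$ norm stays bounded. This assumption fails for the solutions in \cite{bcgs}.

For the Navier--Stokes equations the corresponding questions have classical answers. A Leray solution is regular outside a compact set of times of dimension at most $\frac12$ \cite{leray}, \cite{scheffer}; see \cite{ckn} for the local theory. Those results depend on viscosity. The equation \eqref{nls} is reversible, it gains no global Sobolev regularity, and it has no finite speed of propagation with which to isolate a singularity. We show that for radial data it has a theory of this kind nonetheless.

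We first specify the weak solutions. Given $K\geq1$, call $F\in C^4(\C^m;\R)$ \emph{$K$-admissible} if it is phase-rotation-invariant and
\begin{equation}\label{adm}
\begin{gathered}
|\nabla^jF(z)|\le K|z|^{p+1-j}\quad(j=0,1,2),\\
|z||\nabla F(z)|\le KF(z),\qquad \langle z,\nabla F(z)\rangle\geq4F(z).
\end{gathered}
\end{equation}
When $p>5$, every defocusing potential of order $p+1$ is $K$-admissible for some $K$.

\begin{definition}\label{leray-def}
Let $F_n$ be $K$-admissible potentials, with $K$ independent of $n$, which agree with $F$ on balls $\{|z|\le R_n\}$ with $R_n\to\infty$. Suppose that the classical solutions $u_n$ with potential $F_n$ and data $u_0$ are global. A \emph{Leray solution} of \eqref{nls} is a limit $u$ of a subsequence of the $u_n$ in $C([0,T];L^2_{\rm loc})$ for all $T$. A time $t$ is \emph{regular} if $u$ is bounded on $J\times\R^3$ for some neighbourhood $J$ of $t$ in $[0,\infty)$, and \emph{singular} otherwise.
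\end{definition}

We recall in Section \ref{notation} that Leray solutions exist, solve \eqref{nls} in the sense of distributions, and agree with the classical solution on $[0,T_+)$. Our main result is the following.

\begin{theorem}[Partial regularity and scattering]\label{main}
Let $p>5$ and $m\geq1$, let $F$ be a defocusing potential of order $p+1$, and let $u_0\in H^2(\R^3;\C^m)$ be radial. Let $u$ be any Leray solution of \eqref{nls}, and let $\Sigma$ be its set of singular times.
\begin{itemize}
\item[(i)] The set $\Sigma$ is a compact subset of $(0,\infty)$ of Hausdorff dimension at most
$$1-\frac{2}{p-1}.$$
In particular it has measure zero. On each component of $[0,\infty)\setminus\Sigma$, the solution is continuous in $H^1$ and $H(u)$ is constant.
\item[(ii)] There is a time $T_*$ such that $u$ is bounded on $[T_*,\infty)\times\R^3$. If $|x|u_0\in L^2$, then $T_*$ can be chosen to depend only on $p$, $m$, $K$ and upper bounds for $\|u_0\|_{H^2}$ and $\||x|u_0\|_{L^2}$.
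\item[(iii)] There is $u_+\in H^1$ such that $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$ as $t\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}[Blowup or scattering]\label{dichotomy}
Let $p$, $F$, $u_0$ be as above. The classical solution either blows up in finite time, or is global and scatters in $H^2$. If $|x|u_0\in L^2$, it cannot blow up later than the time $T_*$ of Theorem \ref{main}(ii).
\end{corollary}

\begin{table}[ht]
\caption{The scalar defocusing NLS on $\R^3$ with radial $H^2$ data. The last two entries of the bottom row are proved in this paper.}
\begin{tabular}{|l|l|l|l|}
\hline
Exponent & Finite time blowup & Singular times & Global solutions\\
\hline
$\frac73<p\le5$ & No & None & Scatter\\
$p>5$ & Yes, for $p=27$ & Dimension $\le1-\frac2{p-1}$ & Scatter\\
\hline
\end{tabular}
\end{table}

Thus blowup in infinite time is impossible for radial solutions, and so is any other global behaviour that is not asymptotically free. By \cite{bcgs}, the set $\Sigma$ can be non-empty. We know of no earlier partial regularity theorem for an energy-supercritical Schr\"odinger equation. For singular times of weak solutions to a critical focusing problem, see \cite{tao-weak}.

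The theorem has some limitations. Radial symmetry is essential to our proof. We do not prove that Leray solutions are unique, and we do not know whether the dimension bound is sharp. As in \cite{ckn}, regularity means boundedness. A singularity may emit rough radiation, and we do not claim that the solution returns to $H^2$ afterwards. On the other hand, the proof uses no special property of the scalar equation. It therefore shows how much regularity survives on the permitted side of the barrier in \cite{tao-nls}.

The dimension bound comes from a simple count. By the Morawetz inequality of Lin and Strauss \cite{ls}, localised as in \cite{bourgain-99}, the energy in a ball of radius $r$ about the origin has time integral $O(r)$. Scaling suggests that a singularity should contribute $r^{2s_c}$ to this integral during a time interval of length $r^2$. There is room for $O(r^{1-2s_c})$ such intervals, which corresponds to dimension $s_c-\frac12=1-a$. To make this rigorous we need an $\eps$-regularity theorem. It is stated as Theorem \ref{main-2}, and is proved by a series of reductions.

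The theorem is first reduced to a single step, in which smallness of the local energy at all scales down to $r$ is improved by a power of $r$ at the scale $r/2$; see Theorem \ref{main-3}. In this step we must control all the waves that enter a small parabolic cylinder from outside. Those produced in the distant past are smooth, by dispersion. Those produced at a distance from the origin are more dangerous, since they may focus. We show that small local energy forces the amplitude to be small on annuli (Proposition \ref{amp}, proved in Appendix \ref{amp-app}). Local smoothing then places these waves in $\dot H^\sigma$ for $\sigma$ close to $\frac32$. This is above the critical regularity for every $p$, because $s_c<\frac32$ in three dimensions.

What remains is the field generated inside the cylinder. At a well-chosen time, the part of it that has already left is outgoing, and is harmless however much energy it carries. The part that has not left has small energy. Being generated by a source that is very small in $L^1$, it has much smaller mass. Its momentum, which is bounded by the geometric mean of mass and energy, is therefore smaller than its energy by a power of $r$. The Morawetz identity converts this into the required improvement; see Theorem \ref{main-4}.

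The outline of the argument follows the $\eps$-regularity method of \cite{ckn}. Separating the distant and recent past in Duhamel's formula is a familiar device in large data scattering theory \cite{tao-radial}, \cite{dm}. Our energy comparison is of the kind used for weak--strong uniqueness in \cite{struwe}.

\section{Notation}\label{notation}

We fix $p>5$, $m$, $K$, and a number $E_0\geq\|u_0\|_{H^2}$. We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on these parameters and on any others that we indicate. Note that $0<a<\frac12$. A \emph{dyadic} number is an integer power of two, $B_r\coloneqq\{|x|\le r\}$, and $P_{\le M}$, $P_{>M}$ are the usual smooth Fourier projections. We use $\langle\cdot,\cdot\rangle_{L^2}$ for the real inner product on $L^2$.

A \emph{solution} will mean a radial classical solution of \eqref{nls}, for some $K$-admissible potential $F$, with $\|u_0\|_{H^2}\le E_0$. We write $N\coloneqq(\nabla F)(u)$. Phase invariance and \eqref{adm} give
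\begin{equation}\label{pointwise}
\langle iu,N\rangle=0,\qquad |N|^{\frac{p+1}{p}}\lesssim F(u),\qquad |N|\lesssim|u|^2+F(u).
\end{equation}
The conservation laws and the radial Sobolev inequality then give, at every time,
\begin{equation}\label{apriori}
\|u\|_{H^1}+\|F(u)\|_{L^1}+\|N\|_{L^1}+\||x|u\|_{L^\infty}\lesssim1.
\end{equation}

\subsection*{Local energy and scaling}
For $t\geq r^2$ we define
\begin{equation}\label{Y-def}
Y(t,r)\coloneqq r^{2a-3}\int_{t-r^2}^t\int_{B_r}|\nabla u|^2+r^{-2}|u|^2+F(u)\ dx\,ds.
\end{equation}
The rescaled field
\begin{equation}\label{rescale}
u_r(t,x)\coloneqq r^au(t_*+r^2t,rx)
\end{equation}
solves the equation with potential $r^{2+2a}F(r^{-a}z)$. This potential is again $K$-admissible, because $2+2a=a(p+1)$. The quantity $Y(0,\rho)$ for $u_r$ equals $Y(t_*,r\rho)$ for $u$.

\subsection*{Linear estimates}
We use the standard dispersive and Strichartz estimates \cite{cazenave}, \cite{tao-book}. We also use the dual local smoothing estimate \cite{cs}, \cite{kpv}: on $\R$ or $\R^3$, if $g(t,\cdot)$ is supported in a fixed ball of radius $\rho$, then for any interval $I$,
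\begin{equation}\label{smoothing}
\Big\|\int_Ie^{-is\Delta}g(s)\,ds\Big\|_{\dot H^{1/2}}\lesssim\rho^{1/2}\|g\|_{L^2_{t,x}}.
\end{equation}
Apply this to $g$ and $\nabla g$, interpolate, and use the Poincar\'e inequality. For $\frac12\le\sigma\le\frac32$ we get
\begin{equation}\label{smoothing-2}
\Big\|\int_Ie^{-is\Delta}g(s)\,ds\Big\|_{\dot H^{\sigma}}\lesssim\rho^{2-\sigma}\|\nabla g\|_{L^2_{t,x}}.
\end{equation}

\subsection*{The Morawetz identity}
Let $W\in C_tH^2\cap C^1_tL^2$ solve $i\partial_tW+\Delta W=S$, and let $b\coloneqq(r^2+|x|^2)^{1/2}$. Integration by parts gives
\begin{equation}\label{morawetz}
\begin{split}
\frac{d}{dt}\int\partial_jb\,\langle iW,\partial_jW\rangle\,dx
&=\int2\,\partial_j\partial_kb\,\langle\partial_jW,\partial_kW\rangle-\tfrac12(\Delta^2b)|W|^2\,dx\\
&\quad+\big\langle S,\,2\nabla b\cdot\nabla W+(\Delta b)W\big\rangle_{L^2},
\end{split}
\end{equation}
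with summation over repeated indices. In three dimensions,
\begin{equation}\label{weight}
|\nabla b|\le1,\qquad\nabla^2b\geq\frac{r^2}{b^3}I,\qquad\frac2b\le\Delta b\le\frac3b,\qquad-\Delta^2b=\frac{15r^4}{b^7}.
\end{equation}
When $W=u$ and $S=N$, the last term in \eqref{morawetz} equals $\int\Delta b\,(\langle u,N\rangle-2F(u))\,dx$, which is at least $2\int\Delta b\,F(u)\,dx$. Hence any solution on $[0,T]$ obeys
\begin{equation}\label{mor-1}
\int_0^T\int_{B_r}|\nabla u|^2+r^{-2}|u|^2+F(u)\ dx\,dt\lesssim r
\end{equation}
for every $r>0$. Letting $r\to0$ in the potential term, we also get
\begin{equation}\label{mor-2}
\int_0^T\int_{\R^3}\frac{F(u)}{|x|}\,dx\,dt\lesssim1.
\end{equation}

\subsection*{Existence of Leray solutions}
Let $F$ be a defocusing potential of order $p+1$. Choose a smooth increasing function $\theta$ with $\theta(s)=s$ for $s\le1$, with $\theta(s)=cs^{4/(p+1)}$ for $s\geq2$, and with $\frac4{p+1}\le s\theta'/\theta\le1$ throughout. The potentials
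\begin{equation}\label{trunc}
F_n\coloneqq n\,\theta(F/n)
\end{equation}
obey \eqref{adm} uniformly in $n$, and are homogeneous of order four for large $z$. The corresponding equations are energy-subcritical, and are globally well-posed in $H^1$ and in $H^2$ by the usual theory of the cubic equation \cite{cazenave}, \cite{tao-book}.

For any sequence as in Definition \ref{leray-def}, \eqref{apriori} bounds $u_n$ in $L^\infty_tH^1$ and $\partial_tu_n$ in $L^\infty_tH^{-2}$. So a subsequence converges in $C([0,T];L^2_{\rm loc})$ for all $T$. By \eqref{pointwise} the nonlinearities are bounded in $L^\infty_tL^{(p+1)/p}$, so the limit solves \eqref{nls} in distributions. It inherits \eqref{apriori} and \eqref{mor-2} by Fatou's lemma. If $T<T_+$, then by uniqueness $u_n$ equals the classical solution on $[0,T]$ for all large $n$.

\section{Reduction to an $\eps$-regularity theorem}

We deduce Theorem \ref{main} from the following statement about classical solutions. Its constants are uniform over all $K$-admissible potentials.

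\begin{theorem}[First reduction]\label{main-2}
Let $0<\beta\le\frac7{10}a$. There is a dyadic $r_*(\beta)\le\frac12$ such that, for every dyadic $r_0\le r_*(\beta)$, there is a dyadic $r_1\le r_0$ with the following property. If $u$ is a solution on $[0,t]$, with $t\geq r_0^2$, and
\begin{equation}\label{hyp}
Y(t,r)\le r^{2\beta}\quad\text{for all dyadic }r\in[r_1,r_0],
\end{equation}
then
\begin{equation}\label{subcrit}
|u(t,x)|\lesssim_{\beta,r_0}|x|^{-a/3}\quad\text{for }0<|x|\le1.
\end{equation}
\end{theorem}

The hypothesis involves only finitely many scales, which is what allows us to pass to weak limits. We assume Theorem \ref{main-2} for the rest of this section.

\subsection*{From \eqref{subcrit} to boundedness}
Suppose that \eqref{subcrit} holds at all times in $[t-\tau,t]$. Since $(p-1)a/3=\frac23$, the bounds \eqref{subcrit} and \eqref{apriori} place $|u|^{p-1}$ in $L^4(\R^3)$ at these times. Hence
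$$\|N\|_{W^{1,4/3}}\lesssim\big\||u|^{p-1}\big\|_{L^4}\|u\|_{H^1}\lesssim_{\beta,r_0}1.$$
Duhamel's formula, the dispersive estimates, and the embeddings of $H^2$ and $W^{1,4}$ in $L^\infty$ now give
\begin{equation}\label{bounded}
\begin{split}
\|u(t)\|_{L^\infty}&\lesssim\|u_0\|_{H^2}+\int_0^{t-\tau}\frac{\|N(s)\|_{L^1}}{(t-s)^{3/2}}\,ds+\int_{t-\tau}^t\frac{\|N(s)\|_{W^{1,4/3}}}{(t-s)^{3/4}}\,ds\\
&\lesssim_{\beta,r_0,\tau}1.
\end{split}
\end{equation}

\subsection*{The singular set}
Let $u=\lim u_n$ be a Leray solution. For dyadic $r\le1$, define measures on $[0,\infty)$ by
$$d\nu_r^n(t)\coloneqq\Big(\int_{B_r}|\nabla u_n|^2+r^{-2}|u_n|^2+F_n(u_n)\,dx\Big)dt.$$
By \eqref{mor-1} these have total mass $O(r)$. After passing to a subsequence, $\nu_r^n$ converges vaguely, for each $r$, to a measure $\nu_r$ of mass $O(r)$. For compact intervals $J$ we have $\limsup_n\nu^n_r(J)\le\nu_r(J)$.

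Fix $0<\beta\le\frac7{10}a$ and set
$$\Sigma_{\beta,r}\coloneqq\{t>0:\nu_r([t-2r^2,t+2r^2])\geq r^{3-2a+2\beta}\}.$$
A $5r^2$-separated subset of $\Sigma_{\beta,r}$ has $O(r^{-2(1-a+\beta)})$ elements. So $\Sigma_{\beta,r}$ can be covered by that many intervals of length $10r^2$. Consequently the set $\Sigma_\beta$ of times that lie in $\Sigma_{\beta,r}$ for infinitely many dyadic $r$ has Hausdorff dimension at most $1-a+\beta$.

Suppose that $t>0$ is not in $\Sigma_\beta$. Choose a dyadic $r_0\le r_*(\beta)$ with $2r_0^2\le t$, so small that $t\notin\Sigma_{\beta,r}$ for all dyadic $r\le r_0$. Let $r_1$ be given by Theorem \ref{main-2}. For all large $n$, the solution $u_n$ obeys \eqref{hyp} at every time $t'$ with $|t'-t|\le r_1^2$. By \eqref{bounded}, the $u_n$ are uniformly bounded for $|t'-t|\le r_1^2/2$, and so $t$ is regular. Times in $[0,T_+)$ are also regular. Thus $\Sigma\subset\Sigma_\beta\cap[T_+,\infty)$, and letting $\beta\to0$ gives the dimension bound.

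The set $\Sigma$ is closed by definition, and its boundedness will follow from (ii). On a compact interval of regular times, $u$ is bounded and so solves the subcritical equation with potential \eqref{trunc} for large $n$. It is therefore continuous in $H^1$ and conserves the Hamiltonian there. This gives (i).

\subsection*{Large times}
Take $\beta=\frac7{10}a$ and $r_0=r_*(\beta)$, with the corresponding $r_1$. The measures $\nu_r$ are finite, so there is $T_*\geq3$ such that
\begin{equation}\label{tail}
\nu_r([T_*-2,\infty))<r^{3-2a+2\beta}\quad\text{for all dyadic }r\in[r_1,r_0].
\end{equation}
Given $t\geq T_*$, the hypothesis \eqref{hyp} holds for $u_n$ throughout $[t-1,t]$ once $n$ is large. By \eqref{bounded}, $\|u(t)\|_{L^\infty}\lesssim1$.

If $|x|u_0\in L^2$, the pseudo-conformal identity for a solution reads
$$\frac{d}{dt}\Big(\|(x+2it\nabla)u\|_{L^2}^2+8t^2\int F(u)\,dx\Big)=t\int40F(u)-12\langle u,N\rangle\,dx,$$
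and the right side is non-positive by \eqref{adm}. We apply this to $u_n$, allowing constants to depend on $\||x|u_0\|_{L^2}$. It gives $\int F_n(u_n)\,dx\lesssim t^{-2}$ and $\int_{B_1}|\nabla u_n|^2\,dx\lesssim t^{-2}$. Sobolev embedding applied to $e^{-i|x|^2/4t}u_n$ gives $\|u_n\|_{L^6}\lesssim t^{-1}$. Hence $\nu_r([T,\infty))\lesssim r^{-2}T^{-1}$ for $T\geq 1$, and \eqref{tail} holds with a time $T_*$ that depends only on the stated quantities. This proves (ii).

\subsection*{Scattering}
By \eqref{mor-2} and the bound on $|x|u$ in \eqref{apriori}, we have $u\in L^{p+2}_{t,x}$. Since $u$ is bounded for $t\geq T_*$ and $\frac52(p-2)\geq p+2$, it follows that
\begin{equation}\label{52}
|u|^{p-1},\ |u|^{p-2}\in L^{5/2}([T_*,\infty)\times\R^3).
\end{equation}
On any time interval, H\"older's inequality gives
$$\|N\|_{L^{10/7}_tW^{1,10/7}_x}\lesssim\big\||u|^{p-1}\big\|_{L^{5/2}_{t,x}}\|u\|_{L^{10/3}_tW^{1,10/3}_x}.$$
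The last norm is finite on compact subintervals of $[T_*,\infty)$, because $N\in L^\infty_tH^1$ there. Divide $[T_*,\infty)$ into finitely many intervals on which the norms in \eqref{52} are small. The Strichartz estimates then show that both sides are finite on all of $[T_*,\infty)$. Hence $e^{-it\Delta}u(t)$ converges in $H^1$, which is (iii).

For Corollary \ref{dichotomy}, suppose first that the classical solution is global. Then it is a Leray solution, and \eqref{52} holds. We repeat the last argument with two derivatives, using
$$|\nabla^2N|\lesssim_F|u|^{p-1}|\nabla^2u|+|u|^{p-2}|\nabla u|^2,\qquad\|\nabla u\|_{L^{20/3}}^2\lesssim\|u\|_{L^\infty}\|\nabla^2u\|_{L^{10/3}},$$
and obtain scattering in $H^2$. If instead $T_+<\infty$, then $T_+\in\Sigma$, and so $T_+\le T_*$.

Our task is now to prove Theorem \ref{main-2}.

\section{Reduction to a single change of scale}

The quantity $Y$ is a time average, so it does not obviously control the solution at individual times. The next proposition shows that it does so away from the origin, up to a logarithm. Its proof is a one-dimensional argument independent of the rest of the paper, and is given in Appendix \ref{amp-app}.

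\begin{proposition}[Amplitude on annuli]\label{amp}
Let $0<\beta\le a$. There is a dyadic $r_*(\beta)\le\frac12$ with the following property. Let $u$ be a solution on $[0,t_*]$, and let $r$ be dyadic with $16r\le r_*(\beta)$, $(16r)^2\le t_*$ and $Y(t_*,16r)\le(16r)^{2\beta}$. Then
$$|u(t,x)|\lesssim_\beta r^{\beta-a}\log^2\frac1r\qquad\text{for }t_*-4r^2\le t\le t_*,\quad r\le|x|\le4r.$$
\end{proposition}

From now on $r_*(\beta)$ denotes this radius. We obtain Theorem \ref{main-2} by iterating the following improvement.

\begin{theorem}[Second reduction]\label{main-3}
Let $0<\beta\le\frac7{10}a$, and let $r$, $r_0$ be dyadic with $4r\le r_0\le r_*(\beta)$. Let $u$ be a solution on $[0,t_*]$, with $t_*\geq r_0^2$, such that $Y(t_*,\lambda)\le\lambda^{2\beta}$ for all dyadic $\lambda\in[r,r_0]$. Then
$$Y(t_*,r/2)\le C(\beta,r_0)\,r^{\frac{41}{20}\beta}.$$
\end{theorem}

To see that this is enough, let $\beta'\coloneqq\frac{101}{100}\beta$. Since $2\beta'<\frac{41}{20}\beta$, we can choose a dyadic $r_1\le r_0/4$ such that
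$$C(\beta,r_0)r^{\frac{41}{20}\beta}\le(r/2)^{2\beta'}\quad\text{for all }r\le r_1.$$
If \eqref{hyp} holds, then induction on the scale gives $Y(t,r)\le r^{2\beta'}$ for every dyadic $r\le r_1/2$.

We may now repeat the argument, with $\beta$ replaced by $\min(\beta',\frac7{10}a)$ and with a smaller $r_0$. No new hypothesis is needed, because the required bound is already known at all small scales. After finitely many repetitions we find that $Y(t,r)\le r^{\frac75a}$ for all dyadic $r\le r_2$, where $r_2$ depends on $\beta$ and the original $r_0$ but not on $u$.

Proposition \ref{amp} now gives $|u(t,x)|\lesssim|x|^{-\frac3{10}a}\log^2(1/|x|)$ for $|x|$ below a fixed radius. For larger $|x|$ we use \eqref{apriori}. This proves \eqref{subcrit}, and leaves us with Theorem \ref{main-3}.

\section{Eliminating the past and the exterior}

Fix a smooth radial non-increasing cutoff $\chi$ that equals one on $B_1$ and is supported in $B_2$. We shall reduce Theorem \ref{main-3} to an estimate in which the nonlinearity is localised by $\chi$, and everything else enters through two small terms $Z$ and $f$.

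\begin{theorem}[Third reduction]\label{main-4}
Let $0<\delta\le\eps$ and $I=[t_0,0]$, where $-\frac12\le t_0\le-\frac14$. Let $u\in C(I;H^2)$ solve the equation in \eqref{nls} with a $K$-admissible potential. Suppose that $u=Z+W$, where $W\in C(I;H^2)\cap C^1(I;L^2)$ and
\begin{equation}\label{W-eq}
i\partial_tW+\Delta W=\chi N+f.
\end{equation}
Suppose also that
\begin{gather}
\|Z\|_{L^\infty_tC^2(B_2)}+\|f\|_{L^1_tH^1}+\|\chi N\|_{L^1_{t,x}}+\|W(t_0)\|_{L^2}\lesssim\delta,\label{small-1}\\
\|\nabla W(t_0)\|_{L^2}^2+\int\chi F(u(t_0))\,dx\lesssim\eps^2,\label{small-2}
\end{gather}
with time norms taken over $I$. Then
$$\int_I\int_{B_1}|\nabla u|^2+|u|^2+F(u)\ dx\,dt\lesssim\delta\eps.$$
\end{theorem}

No bound on the total mass or energy of $u$ is assumed here. This is important, since both become large under the rescaling \eqref{rescale}.

We now derive Theorem \ref{main-3} from Theorem \ref{main-4}. In the rest of this section, constants may depend on $\beta$ and $r_0$. We replace $u$ by the rescaled field \eqref{rescale}, which is defined on $[t_-,0]$ with $t_-\coloneqq-t_*/r^2\le-16$. Put
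$$\eps\coloneqq r^\beta,\qquad\gamma\coloneqq\tfrac{21}{20}\beta,\qquad\delta\coloneqq r^\gamma=\eps^{21/20},\qquad\sigma\coloneqq\tfrac32-\tfrac a4.$$
Thus $1<\sigma<\frac32$ and $\gamma<\frac34a$. As $\delta\eps=r^{\frac{41}{20}\beta}$, it is enough to produce a decomposition obeying \eqref{W-eq}--\eqref{small-2}.

The hypothesis at scale $4r$ says that
\begin{equation}\label{local}
\int_{-16}^0\int_{B_4}|\nabla u|^2+|u|^2+F(u)\ dx\,dt\lesssim\eps^2.
\end{equation}
By \eqref{pointwise}, H\"older's inequality and $\frac{2p}{p+1}>\frac53$, we deduce that
\begin{equation}\label{inner}
\|\chi N\|_{L^1([-1,0]\times\R^3)}\lesssim\eps^{5/3}\le\delta.
\end{equation}

\subsection*{Decomposing the nonlinearity}
Extend $N$ by zero to $t<t_-$, and write $\chi_\rho(x)\coloneqq\chi(x/\rho)$. For dyadic $\rho\geq1$ set
$$g_\rho\coloneqq(\chi_{2\rho}-\chi_\rho)1_{[-4\rho^2,0]}(t)N,\qquad k_\rho\coloneqq\chi_\rho1_{[-4\rho^2,-\rho^2)}(t)N.$$
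The term $g_\rho$ is at distance about $\rho$ from the origin, and the term $k_\rho$ lies about $\rho^2$ in the past. By telescoping,
$$N=\chi1_{[-1,0]}(t)N+\sum_\rho g_\rho+\sum_\rho k_\rho.$$
For $t\in[-1,0]$ we have $\sum_\rho g_\rho=(1-\chi)N$ and $k_\rho=0$. We claim that
\begin{equation}\label{pieces}
\rho^{\frac12+a}\|\nabla g_\rho\|_{L^2_{t,x}}+\rho^{a-3}\|k_\rho\|_{L^1_{t,x}}\lesssim\delta\rho^\gamma.
\end{equation}

The left side is scale-invariant. We may therefore compute it in the original variables, with $\rho$ replaced by $\lambda\coloneqq r\rho$, and the right side is then $\lambda^\gamma$. We use the pointwise bound $|\nabla g_\lambda|\lesssim|u|^{p-1}(|\nabla u|+|u|/\lambda)$ on the support of $g_\lambda$.

Suppose first that $16\lambda\le r_0$. On this support Proposition \ref{amp} gives
$$|u|^{p-1}\lesssim\lambda^{-2}\big(\lambda^\beta\log^2(1/\lambda)\big)^{p-1}\lesssim\lambda^{-2+\beta}.$$
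Combined with the bound on $Y(t_*,16\lambda)$, this yields
$$\|\nabla g_\lambda\|_{L^2_{t,x}}\lesssim\lambda^{-2+\beta}\lambda^{\frac32-a+\beta}=\lambda^{-\frac12-a+2\beta}.$$
By \eqref{pointwise} and H\"older's inequality,
$$\|k_\lambda\|_{L^1_{t,x}}\lesssim\lambda^{\frac5{p+1}}\big(\lambda^{3-2a+2\beta}\big)^{\frac p{p+1}}\le\lambda^{3-a+\frac53\beta}.$$
Since $\gamma\le\frac53\beta$, the claim follows in this case.

If instead $16\lambda>r_0$, we use only \eqref{apriori}. It gives $\|\nabla g_\lambda\|_{L^2_{t,x}}\lesssim\lambda\cdot\lambda^{-(p-1)}$ and $\|k_\lambda\|_{L^1_{t,x}}\lesssim\lambda^2$. The left side of \eqref{pieces} is then $O(\lambda^{\frac52+a-p}+\lambda^{a-1})$. Both exponents are negative, so this is $O(1)$, which is acceptable because $\lambda\gtrsim1$. This proves \eqref{pieces}.

\subsection*{Decomposing the solution}
We return to the rescaled variables. Duhamel's formula gives $u=h+z+w$ on $[-1,0]$, where
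\begin{align*}
h(t)&\coloneqq e^{i(t-t_-)\Delta}u(t_-)-i\sum_\rho\int_{t_-}^te^{i(t-s)\Delta}g_\rho(s)\,ds,\\
z(t)&\coloneqq-i\sum_\rho\int_{t_-}^{-1}e^{i(t-s)\Delta}k_\rho(s)\,ds,\\
w(t)&\coloneqq-i\int_{-1}^te^{i(t-s)\Delta}\chi N(s)\,ds.
\end{align*}
Each of these lies in $C_tH^2\cap C^1_tL^2$ on this interval.

By scaling, $\|u(t_-)\|_{\dot H^\sigma}=r^{3a/4}\|u_0\|_{\dot H^\sigma}\lesssim\delta$. From \eqref{smoothing-2} and \eqref{pieces} we obtain
$$\|h(t)\|_{\dot H^\sigma}\lesssim\delta+\delta\sum_\rho\rho^{2-\sigma}\rho^{-\frac12-a+\gamma}=\delta+\delta\sum_\rho\rho^{\gamma-\frac34a}\lesssim\delta.$$
Because $1<\sigma<\frac32$, this implies
\begin{equation}\label{h-bound}
\|P_{\le1}h(t)\|_{C^2(\R^3)}+\|P_{>1}h(t)\|_{H^1}\lesssim\delta.
\end{equation}

Next, let $\mathcal K_\tau(x)\coloneqq(4\pi i\tau)^{-3/2}e^{i|x|^2/4\tau}$ be the Schr\"odinger kernel. If $t\in[-\frac12,0]$, $x\in B_4$, and $(s,y)$ is in the support of $k_\rho$, then $t-s\geq\rho^2/2$ and $|x-y|\lesssim\rho$. So $\mathcal K_{t-s}(x-y)$ and its first two derivatives in $x$ are $O(\rho^{-3})$. By \eqref{pieces},
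\begin{equation}\label{z-bound}
\|z(t)\|_{C^2(B_4)}\lesssim\delta\sum_\rho\rho^{\gamma-a}\lesssim\delta\qquad\text{for }-\tfrac12\le t\le0.
\end{equation}

\subsection*{The waves that have not escaped}
By \eqref{local}, there is $t_0\in[-\frac12,-\frac14]$ with
\begin{equation}\label{good-time}
\int_{B_4}|\nabla u(t_0)|^2+|u(t_0)|^2+F(u(t_0))\ dx\lesssim\eps^2.
\end{equation}
Let $\zeta$ be a smooth cutoff that equals one on $B_3$ and is supported in $B_4$. Since $w=u-h-z$, the bounds \eqref{h-bound}--\eqref{good-time} give $\|\zeta w(t_0)\|_{H^1}\lesssim\eps$. On the other hand, $L^1(\R^3)$ embeds in $H^{-2}$, so \eqref{inner} gives $\|\zeta w(t_0)\|_{H^{-2}}\lesssim\eps^{5/3}$. Interpolating with weights $\frac23$ and $\frac13$, we find
\begin{equation}\label{near}
\|\zeta w(t_0)\|_{H^1}\lesssim\eps,\qquad\|\zeta w(t_0)\|_{L^2}\lesssim\eps^{11/9}\le\delta.
\end{equation}

\subsection*{The waves that have escaped}
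We have no useful bound on the energy of $(1-\zeta)w(t_0)$. However, this field does not come back: we claim that
\begin{equation}\label{far}
\|e^{i(t-t_0)\Delta}(1-\zeta)w(t_0)\|_{C^2(B_2)}\lesssim\delta\qquad\text{for }t_0\le t\le0.
\end{equation}
For $\tau,\tau'>0$, completing the square gives
$$\mathcal K_\tau(x-\xi)\mathcal K_{\tau'}(\xi-y)=\mathcal K_{\tau+\tau'}(x-y)\mathcal K_\kappa(\xi_*-\xi),$$
where
$$\kappa\coloneqq\frac{\tau\tau'}{\tau+\tau'},\qquad\xi_*\coloneqq\frac{\tau'x+\tau y}{\tau+\tau'}.$$
Hence the operator $e^{i\tau\Delta}(1-\zeta)e^{i\tau'\Delta}$ has kernel
\begin{equation}\label{kernel}
\mathcal K_{\tau+\tau'}(x-y)\,\big(1-e^{i\kappa\Delta}\zeta\big)(\xi_*).
\end{equation}

Let $x,y\in B_2$ and $\tau+\tau'\le1$. Then $\xi_*\in B_2$. As $\zeta$ is constant near $B_2$, Taylor expansion in $\kappa$ shows that $1-e^{i\kappa\Delta}\zeta$ and its first two derivatives are $O(\kappa^4)$ on $B_2$. The first factor in \eqref{kernel} and its first two derivatives in $x$ are $O((\tau+\tau')^{-7/2})$. Since $\kappa\le\tau+\tau'$, the kernel is bounded in $C^2_x(B_2)$, uniformly in $y$, $\tau$ and $\tau'$. Now take $\tau=t-t_0$ and $\tau'=t_0-s$, and integrate against $\chi N(s,y)$ over $-1\le s\le t_0$. By \eqref{inner} we obtain \eqref{far}.

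\subsection*{Assembling the pieces}
For $t\in[t_0,0]$, define
$$Z(t)\coloneqq z(t)+P_{\le1}h(t)+e^{i(t-t_0)\Delta}(1-\zeta)w(t_0),\qquad W\coloneqq u-Z.$$
Then $(i\partial_t+\Delta)Z=P_{\le1}((1-\chi)N)$, so \eqref{W-eq} holds with $f\coloneqq P_{>1}((1-\chi)N)$. By \eqref{pieces},
$$\|f\|_{L^1_tH^1}\lesssim\sum_\rho\|\nabla g_\rho\|_{L^2_{t,x}}\lesssim\delta.$$
The bound on $Z$ in \eqref{small-1} follows from \eqref{h-bound}, \eqref{z-bound} and \eqref{far}, and the bound on $\chi N$ is \eqref{inner}. Finally,
$$W(t_0)=\zeta w(t_0)+P_{>1}h(t_0),$$
so the remaining bounds in \eqref{small-1} and \eqref{small-2} follow from \eqref{h-bound}, \eqref{good-time} and \eqref{near}. Theorem \ref{main-4} therefore applies, and yields Theorem \ref{main-3}.

\section{Conclusion of the argument}

We prove Theorem \ref{main-4} by applying the mass, energy and momentum identities to $W$, in that order.

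Since $W=u-Z$ and $\langle iu,N\rangle=0$, equation \eqref{W-eq} gives
$$\frac{d}{dt}\frac12\|W\|_{L^2}^2=\langle Z,i\chi N\rangle_{L^2}-\langle W,if\rangle_{L^2}.$$
By \eqref{small-1}, $\sup_I\|W\|_{L^2}^2\lesssim\delta^2+\delta\sup_I\|W\|_{L^2}$, and so
\begin{equation}\label{mass}
\sup_I\|W\|_{L^2}\lesssim\delta.
\end{equation}

Next consider the modified energy
$$\mathcal H(t)\coloneqq\frac12\|\nabla W\|_{L^2}^2+\int\chi F(u)\,dx.$$
We have $\partial_tW=i\Delta W-i\chi N-if$ and $\partial_tu=i\Delta W+i\Delta Z-iN$. Therefore
\begin{align*}
\mathcal H'&=\langle\Delta W,i\chi N+if\rangle_{L^2}+\langle\chi N,i\Delta W+i\Delta Z\rangle_{L^2}\\
&=-\langle\nabla W,i\nabla f\rangle_{L^2}+\langle\chi N,i\Delta Z\rangle_{L^2},
\end{align*}
because the two terms pairing $\Delta W$ with $\chi N$ cancel. By \eqref{small-1} and \eqref{small-2}, $\sup_I\mathcal H\lesssim\eps^2+\delta\sup_I\mathcal H^{1/2}+\delta^2$, and so
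\begin{equation}\label{energy}
\sup_I\|\nabla W\|_{L^2}\lesssim\eps.
\end{equation}

We now integrate \eqref{morawetz} over $I$, with $b=(1+|x|^2)^{1/2}$ and $S=\chi N+f$. By \eqref{mass} and \eqref{energy}, the boundary terms are $O(\delta\eps)$. The contribution of $f$ is at most a constant times $\|f\|_{L^1_tL^2}\sup_I\|W\|_{H^1}$, which is also $O(\delta\eps)$.

In the contribution of $\chi N$ we substitute $W=u-Z$. The terms containing $Z$ contribute $O(\delta^2)$, by \eqref{small-1}. The remaining terms are
\begin{multline*}
\big\langle\chi N,2\nabla b\cdot\nabla u+(\Delta b)u\big\rangle_{L^2}\\
=\int\chi\,\Delta b\,\big(\langle u,N\rangle-2F(u)\big)\,dx-2\int(\nabla\chi\cdot\nabla b)F(u)\,dx.
\end{multline*}
By \eqref{adm}, and because $\chi$ is radially non-increasing, this is at least $2\int\chi\,\Delta b\,F(u)\,dx$. Using \eqref{weight}, we conclude that
$$\int_I\int_{B_1}|\nabla W|^2+|W|^2+F(u)\ dx\,dt\lesssim\delta\eps.$$
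Replacing $W$ by $u=W+Z$ costs $O(\delta^2)$. This proves Theorem \ref{main-4}. Together with the appendix, it completes the proof of Theorem \ref{main} and Corollary \ref{dichotomy}.

\appendix

\section{Proof of the amplitude bound}\label{amp-app}

Here we prove Proposition \ref{amp}. We find two radii at which the solution is small for all the relevant times, and then use a continuity argument between them. Constants may depend on $\beta$.

Rescale by \eqref{rescale}, and write $\eps\coloneqq r^\beta$ and $\ell\coloneqq\log(1/r)$. Let $v(t,y)\coloneqq y\,u(t,ye_1)$ for $\frac14\le y\le16$. This solves the one-dimensional equation
\begin{equation}\label{1d}
i\partial_tv+\partial_y^2v=q,\qquad q(t,y)\coloneqq yN(t,ye_1),\qquad|q|\lesssim|v|^p.
\end{equation}
We must show that $|v|\lesssim\eps\ell^2$ on $[-4,0]\times[1,4]$.

By the hypothesis and \eqref{pointwise}, the function
$$e(y)\coloneqq\int_{-256}^0|\partial_yv|^2+|v|^2+\eps|q|\ dt$$
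satisfies $\int_{1/4}^{16}e\,dy\lesssim\eps^2$. By \eqref{apriori}, scaling and Hardy's inequality, we also have the crude bound
\begin{equation}\label{crude}
\sup_t\|v(t)\|_{H^1([1/4,16])}\lesssim r^{-1}.
\end{equation}

\subsection*{Two good radii}
By the Hardy--Littlewood maximal inequality, there are $R_-\in[\frac12,\frac34]$ and $R_+\in[5,6]$ such that
\begin{equation}\label{maximal}
\int_{|y-R_\pm|\le\lambda}e(y)\,dy\lesssim\lambda\eps^2\qquad\text{for }0<\lambda\le\tfrac14.
\end{equation}
Let $R$ be either of these radii, let $t\in[-8,0]$, and write $Q_\lambda(t,y)\coloneqq[t-\lambda^2,t]\times[y-\lambda,y+\lambda]$. Fix $\phi\in C_c^\infty((-1,1))$ with integral one, and define the averages
$$\mu_\lambda(t)\coloneqq\frac1\lambda\int\phi\Big(\frac{y-R}\lambda\Big)v(t,y)\,dy.$$

For $s\in[t-\lambda^2,t]$, equation \eqref{1d}, an integration by parts and \eqref{maximal} give
$$|\mu_\lambda(s)-\mu_\lambda(t)|\lesssim\lambda^{-2}\iint_{Q_\lambda(t,R)}|\partial_yv|+\lambda^{-1}\iint_{Q_\lambda(t,R)}|q|\lesssim\eps.$$
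With the Poincar\'e inequality in $y$ and \eqref{maximal}, this shows that
$$\lambda^{-3}\iint_{Q_\lambda(t,R)}|v-\mu_\lambda(t)|^2\lesssim\eps^2.$$
Comparing these bounds at $\lambda$ and $\lambda/2$ gives $|\mu_\lambda(t)-\mu_{\lambda/2}(t)|\lesssim\eps$. They also give $|\mu_{1/4}(t)|\lesssim\eps$. Summing over scales, we find that $|\mu_\lambda(t)|\lesssim\eps\ell$ for all dyadic $\lambda\in[r^4,\frac14]$.

Now let $y\in[R_-,R_+]$, and put
$$\lambda\coloneqq\min\big(y-R_-,\ R_+-y,\ \tfrac18\big).$$
If $\lambda<r^4$, we use the nearer radius $R$. By \eqref{crude}, $|v(t,y)-\mu_{r^4}(t)|\lesssim r^2r^{-1}\le\eps$, so that
\begin{equation}\label{edge}
|v(t,y)|\lesssim\eps\ell.
\end{equation}
If $\lambda\geq r^4$, we have instead
\begin{equation}\label{whitney}
\lambda^{-1}\iint_{Q_\lambda(t,y)}|\partial_yv|^2+\lambda^{-3}\iint_{Q_\lambda(t,y)}|v|^2\lesssim\eps^2\ell^2.
\end{equation}
Indeed, when $\lambda<\frac18$ the cylinder $Q_\lambda(t,y)$ lies inside $Q_{2\lambda}(t,R)$, and we apply the preceding bounds at the next dyadic scale. When $\lambda=\frac18$, \eqref{whitney} follows from the bound on $\int e\,dy$.

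\subsection*{The continuity argument}
Choose $t_1\in[-8,-4]$ with $\|v(t_1)\|_{H^1([1/4,16])}\lesssim\eps$. For $t_1\le t\le0$, define
$$A(t)\coloneqq\sup_{[t_1,t]\times[R_-,R_+]}|v|.$$
This is a continuous non-decreasing function, and $A(t_1)\lesssim\eps$. We shall prove that
\begin{equation}\label{boot}
A(t)\lesssim\eps\ell^2+A(t)^p.
\end{equation}
If $r_*(\beta)$ is small enough then $\eps\ell^2$ is small, and \eqref{boot} implies by continuity that $A(0)\lesssim\eps\ell^2$, as required.

Fix $(t,y)\in[t_1,0]\times[R_-,R_+]$, and let $\lambda$ be as above. By \eqref{edge} we may assume that $\lambda\geq r^4$. Let $\psi$ be a smooth cutoff adapted to $Q_\lambda(t,y)$, which equals one at $(t,y)$ and vanishes near the bottom and the sides of the cylinder. Then
$$(i\partial_t+\partial_y^2)(\psi v)=\psi q+g,\qquad g\coloneqq(i\partial_t\psi+\partial_y^2\psi)v+2\,\partial_y\psi\,\partial_yv.$$
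By \eqref{whitney}, $\|g\|_{L^2_{t,y}}\lesssim\lambda^{-1/2}\eps\ell$.

Set $M\coloneqq r^{-12}$. By \eqref{crude}, $\|\psi v(t)\|_{H^1}\lesssim r^{-5}$, so that
$$\|P_{>M}(\psi v)(t)\|_{L^\infty}\lesssim M^{-1/2}r^{-5}=r\le\eps.$$
To bound $P_{\le M}(\psi v)(t)$, we use Duhamel's formula starting from the time $\max(t_1,t-\lambda^2)$. There are three terms.

The initial term vanishes unless the starting time is $t_1$. In that case $\psi v(t_1)$ has $L^2$ norm $O(\lambda^{1/2}\eps)$ and $\dot H^1$ norm $O(\lambda^{-1/2}\eps)$. By the one-dimensional Sobolev inequality, its free evolution is $O(\eps)$ in $L^\infty$.

The cutoff $\psi$ is supported where $R_-\le y\le R_+$. By the dispersive estimate, the term produced by $\psi q$ is therefore bounded in $L^\infty$ by a constant times
$$\int_{t-\lambda^2}^t(t-s)^{-1/2}\lambda A(t)^p\,ds\lesssim A(t)^p.$$

Let $G$ be the term produced by $g$. We have $\|G\|_{L^2}\lesssim\lambda\|g\|_{L^2_{t,y}}\lesssim\lambda^{1/2}\eps\ell$, and \eqref{smoothing} gives $\|G\|_{\dot H^{1/2}}\lesssim\eps\ell$. Apply the Cauchy--Schwarz inequality separately to the frequencies below and above $1/\lambda$. This gives
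$$\|P_{\le M}G\|_{L^\infty}\lesssim\lambda^{-1/2}\|G\|_{L^2}+(\log M)^{1/2}\|G\|_{\dot H^{1/2}}\lesssim\eps\ell^2.$$

Since $P_{\le M}$ is bounded on $L^\infty$, these estimates show that $|v(t,y)|\lesssim\eps\ell^2+A(t)^p$. This proves \eqref{boot}, and with it Proposition \ref{amp}.

\end{document}
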